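# Local mixing and homology of closed geodesics for geometrically finite hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a torsion-free, non-elementary, geometrically finite group of isometries of $\mathbb H^n$ with parabolic elements. We find the asymptotic number of closed geodesics of $\Gamma\backslash\mathbb H^n$ in each homology class, and we prove local mixing for the Bowen–Margulis–Sullivan measure on every abelian cover. The normalization is explicit in terms of the critical exponent, the ranks of the cusps and their images in homology. Both asymptotics are uniform in the homology class, with an operator-stable limit density. We deduce orbital counting for normal subgroups with abelian quotient, and we determine the abelian covers on which the geodesic flow is ergodic.

The proofs rest on a countable Markov coding, built from the separation of parabolic points, in which every deep cusp excursion is a separate letter.

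## 1. Introduction

We count the closed geodesics in each homology class of an arbitrary geometrically finite hyperbolic manifold with cusps, and we prove local mixing on all its abelian covers. Both results come from one local limit theorem, whose scaling and limit law are dictated by the cusps.

On a closed hyperbolic manifold with first Betti number $b$, the number of primitive closed geodesics of length at most $T$ in a fixed homology class is asymptotic to $c\,e^{\delta T}/T^{1+b/2}$. This is due to Phillips–Sarnak [PS] and Katsuda–Sunada [KS]; see [La, Po] for variable curvature.

Cusps can change the power of $T$, because a geodesic winds many times around a cusp in a short time. Epstein [Ep] treated finite volume by spectral methods. In infinite volume, Babillot–Peigné [BP1, BP2] found that the power varies with the critical exponent. Their theorems concern free products of elementary groups in Schottky position, where reduced words code the geodesics. To our knowledge, the general geometrically finite case has been open since their work.

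The dynamical counterpart is local mixing on abelian covers. Oh–Pan [OP] proved it for covers of convex cocompact rank-one manifolds, and Pan [Pa] for covers of finite-area surfaces. Related results include orbital counting without cusps [PoS], Rees's criteria for divergence type [Re1, Re2], and stable laws for windings on surfaces [EFL].

### Setting

Let $\Gamma<\operatorname{Isom}(\mathbb H^n)$ be a torsion-free, non-elementary, geometrically finite discrete group with parabolic elements. Put $M=\Gamma\backslash\mathbb H^n$, and let $\delta$ be the critical exponent. Let $P_1,\dots,P_m$ represent the conjugacy classes of maximal parabolic subgroups, and let $k_j$ be the rank of $P_j$. Then $2\delta>k_j$; see [DOP].

Fix a surjective homomorphism $\phi:\Gamma\to A$ onto an abelian group, for example $A=H_1(M,\mathbb Z)$. Put $V=A\otimes\mathbb R$. Write $\bar z$ for the image of $z\in A$ in $V$, and $\bar\phi:\Gamma\to V$ for the induced map. We normalize Lebesgue measure on $V$ so that $\bar\phi(\Gamma)$ has covolume one.

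Set $V_0=V$. For $k\ge1$, let $V_k$ be the span of the sets $\bar\phi(P_j)$ with $k_j\ge k$. Choose $U_k$ with $V_k=U_k\oplus V_{k+1}$, and put $d_k=\dim U_k$. Only $k<2\delta$ can occur. Let $B_T\in\operatorname{GL}(V)$ act on $U_k$ by the scalar

$$
b_k(T)=\begin{cases}T^{1/(2\delta-k)}&k\ge1,\ 2\delta-k<2,\\ \sqrt{T\log T}&k\ge1,\ 2\delta-k=2,\\ \sqrt T&\text{otherwise.}\end{cases}
$$

Set

$$
N(T)=|A_{\rm tor}|\det B_T=|A_{\rm tor}|\,T^{\kappa}(\log T)^{q/2},\qquad \kappa=\frac{d_0}{2}+\sum_{k\ge1}\frac{d_k}{\min(2,2\delta-k)} .
$$

Here $q=d_{2\delta-2}$ if $2\delta-2$ is a positive integer, and $q=0$ otherwise.

### Closed geodesics in homology classes

Let $\pi(T)$ be the number of primitive oriented closed geodesics in $M$ of length at most $T$. Let $\pi(T,z)$ count those on which $\phi$ takes the value $z$.

**Theorem 1.1.** *There is a continuous probability density $\mathsf g$ on $V$, with $\mathsf g(0)>0$, such that*

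$$
N(T)\,\frac{\pi(T,z)}{\pi(T)}=\mathsf g(B_T^{-1}\bar z)+o(1)\qquad(T\to\infty),
$$

*uniformly in $z\in A$. In particular, for each $z\in A$,*

$$
\pi(T,z)\sim\frac{\mathsf g(0)}{\delta\,|A_{\rm tor}|}\cdot\frac{e^{\delta T}}{T^{1+\kappa}(\log T)^{q/2}}.
$$

The Fourier transform of $\mathsf g$ is described in Proposition 7.2.

**Remark.** In finite volume $2\delta-k_j=n-1$, which gives the three regimes $n=2$, $n=3$ and $n\ge4$ of [Ep]. For an example in infinite volume, take the orientation-preserving subgroup of the Apollonian group. It is free on three parabolic generators, and $\delta=1.305\ldots$. Each of its homology classes contains asymptotically $c\,e^{\delta T}T^{-1-3/(2\delta-1)}$ primitive closed geodesics of length at most $T$.

### BMS local mixing and orbital counting

Let $\mathsf m$ be the Bowen–Margulis–Sullivan (BMS) probability measure on $\mathrm T^1M$. Let $\mathsf m_\phi$ be its lift to $\mathrm T^1M_\phi$, where $M_\phi=\ker\phi\backslash\mathbb H^n$. The deck group of this cover is $A$. Write $\mathcal G_t$ for the geodesic flow.

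**Theorem 1.2.** *For all $f_1,f_2\in C_c(\mathrm T^1M_\phi)$, as $t\to\infty$ and uniformly in $z\in A$,*

$$
N(t)\int f_1(z^{-1}\mathcal G_tv)f_2(v)\,d\mathsf m_\phi(v)=\mathsf g(B_t^{-1}\bar z)\,\mathsf m_\phi(f_1)\,\mathsf m_\phi(f_2)+o(1).
$$

**Corollary 1.3.** *For every $o\in\mathbb H^n$ there is $c_o>0$ such that, for every $z\in A$,*

$$
\#\{\gamma\in\phi^{-1}(z):d(o,\gamma o)\le T\}\sim c_o\,e^{\delta T}/N(T).
$$

**Corollary 1.4.** *The geodesic flow on $(\mathrm T^1M_\phi,\mathsf m_\phi)$ is conservative and ergodic if $\kappa\le1$, and completely dissipative otherwise. The inequality $\kappa\le 1$ holds exactly when $\dim V\le2$ and $2\delta-k_j\ge\dim V$ for every $j$ with $\phi(P_j)$ infinite.*

We obtain leading terms only, and we work in constant curvature throughout.

### Main ideas of the proof

The plan comes from Kim–Oh–Pan [KOP], who prove local mixing for cusped representations in higher rank. Building on Li–Pan [LP], they use heights, separation of parabolic points and ball flipping to construct a countable coding. The coding controls an unbounded vector-valued return cocycle, and its peripheral letters enter their proof of non-integrability. We apply this plan to the cocycle formed by length and homology.

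Two new difficulties arise. The codings of [LP, KOP] are defined up to a null set, whereas we must count group elements and closed geodesics exactly. Also, the homology cocycle can have infinite variance, so we need the precise asymptotics of its tail. The following coding resolves both.

**Theorem 1.5 (Countable Markov coding).** *There are cofinite subsets $P_j^*\subset P_j$, subsets $\mathcal A_{ij}\subset\Gamma$ for $0\le i,j\le m$, and $\varepsilon_0>0$ with the following properties.*

1. *Every $\gamma\ne1$ is uniquely a product $a_0p_1a_1\cdots p_la_l$, where $a_i\in\mathcal A_{j_ij_{i+1}}$, $p_i\in P^*_{j_i}$, $j_0=j_{l+1}=0$ and $j_1,\dots,j_l\ge1$.*
2. *For all $i,j$, we have $\sum_{a\in\mathcal A_{ij}}e^{-(\delta-\varepsilon_0)d(o,ao)}<\infty$, and $|\bar\phi(a)|\ll1+d(o,ao)$ on $\mathcal A_{ij}$.*
3. *All but $O(e^{(\delta-\varepsilon_0)T})$ loxodromic conjugacy classes of length at most $T$ are represented by a unique cyclic word $a_1p_1\cdots a_lp_l$.*

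Thus the heavy tails come only from the explicit letters $p_i$.

To make the coding exact, we choose fundamental domains for the cusps that do not cut any of the small balls around other parabolic points. This follows the construction of nice sets in complex dynamics [RL]. The resulting combinatorics is that of the strong projection axioms of [BBFS]. The growth gap in part (2) uses the free-product argument of [DOP], in the spirit of [Ya].

We then study twisted transfer operators, as in [BP1, AD]. The twisted Poincaré series has one pole near $\delta$, and time reversal forces it to be real. We find the scaling limit of this pole and conclude by Fourier inversion.

### Organization of the paper

Section 2 contains preliminaries.

- Part 1 constructs the coding.
- Part 2 proves exponential moments and non-arithmeticity for the return cocycle.
- Part 3 develops the spectral theory and proves the theorems above.

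### Notation

We write $f\ll g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\ll g\ll f$. The Dirac mass at $x$ is $\mathcal D_x$. For $\chi\in\widehat A$ and $\theta\in V^*$, we abbreviate $\chi(\phi(\gamma))$ to $\chi(\gamma)$ and $\theta(\bar\phi(\gamma))$ to $\theta(\gamma)$. A loxodromic $\gamma$ has translation length $\ell(\gamma)$, attracting fixed point $\gamma^+$ and repelling fixed point $\gamma^-$.

## 2. Geometrically finite groups

Write $\mathbb H=\mathbb H^n$ and $\overline{\mathbb H}=\mathbb H\cup\partial\mathbb H$, and fix $o\in\mathbb H$. Let $\Lambda$ be the limit set, $\Xi$ the set of parabolic fixed points, and $\xi_j$ the fixed point of $P_j$. Put $\mathcal Z=\Lambda\cup\Gamma o$. Choose a $\Gamma$-invariant family of pairwise disjoint open horoballs $H_\xi$, $\xi\in\Xi$, that avoid $\Gamma o$.

### 2.1. Heights, separation and flipping

For $\xi\in\Xi$, pass to an upper half-space model in which $\xi=\infty$ and $H_\xi=\{x_n>1\}$. Let $D_\xi$ be the Euclidean distance on $\overline{\mathbb H}\smallsetminus\{\xi\}$, and let $\operatorname{ht}_\xi$ be the last coordinate. Both are independent of the model and $\Gamma$-equivariant. Put $D_j=D_{\xi_j}$, and $|p|=D_j(o,po)$ for $p\in P_j$.

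Since geodesics are vertical lines or semicircles,

$$
\tfrac12D_\xi(x,y)\le\sup_{[x,y]}\operatorname{ht}_\xi\le\operatorname{ht}_\xi(x)+D_\xi(x,y).\tag{2.1}
$$

For distinct $\xi,\eta\in\Xi$, the *height* $h(\xi,\eta)=e^{-d(H_\xi,H_\eta)}\le1$ is the $D_\xi$-diameter of $H_\eta$. For $x\in\Gamma o$, set $h(\xi,x)=h(x,\xi)=\operatorname{ht}_\xi(x)$. Disjointness of the horoballs gives the separation estimate

$$
D_\xi(\eta,\eta')\ge\sqrt{h(\xi,\eta)h(\xi,\eta')}\qquad(\eta\ne\eta').\tag{2.2}
$$

The models at $\xi$ and $\eta$ differ by an inversion. Hence, for $x,y\notin\{\xi,\eta\}$,

$$
D_\xi(x,\eta)=\frac{h(\xi,\eta)}{D_\eta(x,\xi)},\qquad
D_\xi(x,y)=\frac{h(\xi,\eta)\,D_\eta(x,y)}{D_\eta(x,\xi)\,D_\eta(y,\xi)}.\tag{2.3}
$$

### 2.2. Standard facts

The first two facts are consequences of geometric finiteness [Bo].

**(G1)** The horoballs form a locally finite family, and $\Gamma$ acts cocompactly on the part of the convex hull of $\Lambda$ outside them. So for every $C$ there is $r$ with the following property: a point that lies on a geodesic with endpoints in $\mathcal Z$, and has height at most $C$ at every cusp, belongs to $\Gamma\overline B(o,r)$.

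**(G2)** The group $P_j$ acts properly by $D_j$-isometries. It acts cocompactly on an affine $k_j$-plane $E_j\subset\partial\mathbb H\smallsetminus\{\xi_j\}$, and a subgroup of finite index acts on $E_j$ by translations. The set $\mathcal Z\smallsetminus\{\xi_j\}$ lies within bounded $D_j$-distance of $E_j$, hence of $P_jo$. Moreover, $\#\{p\in P_j:|p|\le t\}\asymp t^{k_j}$ for $t\ge1$.

**(G3)** The BMS measure of $M$ is finite [Su] and mixing [Ba], and $\pi(T)\sim e^{\delta T}/(\delta T)$ [Ro, Chapitre 5].

# Part 1. Cusp geometry and Markov coding

## 3. Construction of the geometric partition

Fix $\xi\in\Xi$. For $\eta\in\Xi\smallsetminus\{\xi\}$, let $B_\eta$ be the open $D_\xi$-ball of radius $h(\xi,\eta)/6$ about $\eta$.

**Lemma 3.1.** *Every connected component of $\bigcup_\eta B_\eta$ has $D_\xi$-diameter at most $1$.*

*Proof.* Consider a connected union of finitely many of these balls, and let $\eta_*$ be a center of largest height $h_*$. We show by induction on the number of balls that the union lies within $h_*/3$ of $\eta_*$.

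Let $W$ be a component of the union of the other balls. It meets $B_{\eta_*}$. By induction it lies within $h'/3$ of a center $\eta'$ of height $h'\le h_*$. By (2.2),

$$
\sqrt{h'h_*}\le D_\xi(\eta',\eta_*)\le h_*/6+h'/3\le h_*/2 .
$$

So $h'\le h_*/4$, and $W$ lies within $h_*/6+2h'/3\le h_*/3$ of $\eta_*$. Any two points of a component of $\bigcup_\eta B_\eta$ lie in such a finite connected union, which proves the lemma. ∎

A *cluster* at $\xi$ is one of these components, or a single point of $\overline{\mathbb H}\smallsetminus\{\xi\}$ outside all of them. The group $P_j$ permutes the clusters at $\xi_j$. It does so freely, since clusters are bounded and $P_j$ is torsion-free.

From each $P_j$-orbit of clusters meeting $\mathcal Z$, choose one cluster. By (G2), we can choose them all within $D_j$-distance $R$ of $o$, for some constant $R$. Let $\Delta_j$ be the intersection of their union with $\mathcal Z$.

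For $\xi=g\xi_j$, the sets $gp\Delta_j$, $p\in P_j$, partition $\mathcal Z\smallsetminus\{\xi\}$. We call them the *tiles* at $\xi$. If $x\in gp\Delta_j$ and $y\in gp'\Delta_j$, put

$$
\widehat D_\xi(x,y)=|p^{-1}p'|.
$$

This is an equivariant pseudometric that vanishes exactly on pairs in a common tile. It satisfies $|\widehat D_\xi-D_\xi|\le2R$. Put $K_0=2R+6$.

**Lemma 3.2.** *Let $\xi\ne\eta$ be in $\Xi$ and let $x\in\mathcal Z\smallsetminus\{\eta\}$. If $D_\eta(\xi,x)>6$, and in particular if $\widehat D_\eta(\xi,x)>K_0$, then $x$ and $\eta$ lie in the same tile at $\xi$.*

*Proof.* By (2.3), $x\in B_\eta$. So $x$ and $\eta$ lie in the same cluster at $\xi$. ∎

## 4. The coding

Let $K\ge2K_0$. For distinct $x,y\in\mathcal Z$, the *deep cusps* between them form the set

$$
\mathcal M(x,y)=\{\xi\in\Xi\smallsetminus\{x,y\}:\widehat D_\xi(x,y)>K\}.
$$

By (2.1), the geodesic $[x,y]$ meets the horoball at each deep cusp. By local finiteness, $\mathcal M(x,y)$ is therefore finite when $x,y\in\Xi\cup\Gamma o$.

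**Lemma 4.1.** *If $\eta\in\mathcal M(x,y)$, then $\mathcal M(x,y)=\mathcal M(x,\eta)\sqcup\{\eta\}\sqcup\mathcal M(\eta,y)$.*

*Proof.* Let $\xi\in\Xi\smallsetminus\{\eta\}$. By the triangle inequality, $\widehat D_\eta(\xi,y)>K_0$ or $\widehat D_\eta(\xi,x)>K_0$. In the first case, $y$ and $\eta$ lie in the same tile at $\xi$ by Lemma 3.2. Thus $\xi\notin\mathcal M(\eta,y)$, and $\xi$ belongs to $\mathcal M(x,y)$ if and only if it belongs to $\mathcal M(x,\eta)$. The second case is symmetric. ∎

### 4.1. The Markov property

Set $\xi_0=o$, $P_0=\{1\}$ and $\Delta_0=\mathcal Z\smallsetminus\{o\}$. For $0\le i,j\le m$, define

$$
\mathcal A_{ij}=\{a\in\Gamma:\ a\xi_j\in\Delta_i,\ \ a^{-1}\xi_i\in\Delta_j,\ \ \mathcal M(\xi_i,a\xi_j)=\emptyset\}.
$$

Then $\mathcal A_{ji}=\mathcal A_{ij}^{-1}$. We fix $K$ so large that every $\mathcal A_{ij}$ is nonempty. For $a\in\mathcal A_{ij}$ with $(i,j)\ne(0,0)$, write $h(a)=h(\xi_i,a\xi_j)$.

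Put $P_j^*=\{p\in P_j:|p|>K\}$. A *letter from $i$ to $j\ge1$* is a pair $e=(a,p)\in\mathcal A_{ij}\times P_j^*$, labelled by $i$ and $j$. It acts as the element $ap$.

**Proposition 4.2.** *Let $0\le i\le m$ and $\mathcal E_i=\{x\in\Delta_i:\mathcal M(\xi_i,x)=\emptyset\}$. Then*

$$
\Delta_i=\mathcal E_i\sqcup\bigsqcup_{j\ge1}\ \bigsqcup_{e\text{ from }i\text{ to }j}e\Delta_j .
$$

*If $x=ex'$ with $x'\in\Delta_j$, then $\mathcal M(\xi_i,x)=\{e\xi_j\}\sqcup e\mathcal M(\xi_j,x')$.*

*Proof.* Let $x=apx'$ with $x'\in\Delta_j$, and put $\eta=a\xi_j$. Since $\xi_i\in a\Delta_j$ and $x\in ap\Delta_j$, we have $\eta\in\mathcal M(\xi_i,x)$. For $i\ge1$, Lemma 3.2 places $x$ in the tile of $\eta$ at $\xi_i$, which is $\Delta_i$. Lemma 4.1 gives the formula for $\mathcal M(\xi_i,x)$.

Conversely, let $x\in\Delta_i\smallsetminus\mathcal E_i$. Choose $\eta\in\mathcal M(\xi_i,x)$ minimizing $\#\mathcal M(\xi_i,\eta)$. By Lemma 4.1, this minimum is zero. Any other $\eta'\in\mathcal M(\xi_i,x)$ then lies in $\mathcal M(\eta,x)$. By Lemma 3.2, $\eta'$ and $x$ lie in the same tile at $\eta$, so

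$$
\eta\in\mathcal M(\xi_i,\eta').\tag{4.1}
$$

Hence $\eta$ is the only element of $\mathcal M(\xi_i,x)$ with $\mathcal M(\xi_i,\eta)=\emptyset$.

There are unique $j$, $a$ and $p\in P_j$ with $\eta=a\xi_j$, $\xi_i\in a\Delta_j$ and $x\in ap\Delta_j$. Here $|p|>K$. Also $\eta\in\Delta_i$ by Lemma 3.2, so $a\in\mathcal A_{ij}$. ∎

Iterating, each $x\in\Delta_i$ has a unique finite or infinite *expansion* $e_1e_2\cdots$, with $x\in e_1\cdots e_l\Delta_{j_l}$ for all $l$. Moreover,

$$
\mathcal M(\xi_i,x)=\{e_1\cdots e_l\,\xi_{j_l}:l\ge1\}.\tag{4.2}
$$

Indeed, suppose $\eta'\in\mathcal M(\xi_i,x)$ is not among the first $l$ of these points. By (4.1) and Lemma 4.1, all $l$ of them belong to $\mathcal M(\xi_i,\eta')$, and this set is finite.

If $x=g\xi_j\in\Delta_i$, the expansion is finite. It ends at a point of $\mathcal E_{j_l}\cap\Gamma\xi_j=\mathcal A_{j_lj}\xi_j$. So $g$ has a unique *normal form*

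$$
g=a_0p_1a_1\cdots p_la_l\,p',\qquad p'\in P_j.\tag{4.3}
$$

The case $i=j=0$ is Theorem 1.5(1). In that case the normal form of $g^{-1}$ is the inverse of that of $g$.

### 4.2. Contraction

From now on, letters go between indices $i,j\ge1$. A *word* is a composable sequence of letters. A nonempty word from $j$ to $j$ is *closed at $j$*.

Let $\mathcal X_j\subset\overline{\mathbb H}\smallsetminus\{\xi_j\}$ be the closed $D_j$-ball of radius $R+1$ about $o$. Let $e=(a,p)$ be a letter from $i$ to $j$, and let $x\in\mathcal X_j$. The quantity $D_j(px,a^{-1}\xi_i)$ differs from $|p|$ by at most $2R+1$, so it is at least $10$. Let $|e'|$ be the derivative of $e$ from $D_j$ to $D_i$. By (2.3),

$$
|e'(x)|=\frac{h(a)}{D_j(px,a^{-1}\xi_i)^2}\asymp\frac{h(a)}{|p|^2},\qquad D_i(ex,a\xi_j)=\frac{h(a)}{D_j(px,a^{-1}\xi_i)}.\tag{4.4}
$$

Thus $e$ maps $\mathcal X_j$ into $\mathcal X_i$ and contracts distances by a factor of at least $100$. The functions $\log|e'|$ are uniformly Lipschitz. Summing a geometric series, so are the functions $\log|w'|$ for all words $w$. Finally, a word multiplies the height of $x$ by $|w'(x)|$.

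### 4.3. Closed geodesics

**Proposition 4.3.**

1. *A closed word $w$ at $j$ is loxodromic, with $\ell(w)=-\log|w'(w^+)|$. The point $w^+$ lies in $\Delta_j$ and has expansion $www\cdots$, and $\xi_j\in\mathcal M(w^-,w^+)$. Distinct closed words at $j$ are distinct elements of $\Gamma$.*
2. *A loxodromic $\gamma$ is conjugate to a closed word if and only if $\mathcal M(\gamma^-,\gamma^+)\ne\emptyset$. That word is unique up to cyclic rotation.*

*Proof.* (1) The word $w$ contracts $\mathcal X_j$, so it has a fixed point there with derivative less than one. This point is $w^+$, and the formula for $\ell(w)$ follows.

Let $e_1$ be the first letter, from $j$ to $j_1$. Since $w^+\in e_1\mathcal X_{j_1}$, we have $D_{e_1\xi_{j_1}}(\xi_j,w^+)\ge10$. Lemma 3.2 gives $w^+\in\Delta_j$. Applying this to all rotations of $w$ identifies the expansion.

Let $p$ be the parabolic part of the last letter. Then $pw^{-1}p^{-1}$ is again a closed word at $j$. So $w^-\in p^{-1}\Delta_j$, and $\xi_j\in\mathcal M(w^-,w^+)$.

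If two closed words at $j$ agree in $\Gamma$, they are initial segments of the same expansion. They then have the same length, because a nonempty word is a strict contraction.

(2) Necessity follows from (1). Suppose that $\mathcal M(\gamma^-,\gamma^+)\neq\emptyset$. After conjugating, $\xi_j\in\mathcal M(\gamma^-,\gamma^+)$ and $\gamma^+\in\Delta_j$. We claim:

> If $g\xi_i\in\mathcal M(\gamma^-,\gamma^+)$ and $\gamma^+\in g\Delta_i$, then for all large $k$ the element $\gamma^kg$ is an initial word, ending at $i$, of the expansion of $\gamma^+$.

The points $\eta_k=\gamma^kg\xi_i$ lie in $\mathcal M(\gamma^-,\gamma^+)$ and tend to $\gamma^+$. By Lemma 3.2, $\mathcal M(\gamma^-,\xi_j)$ lies in the tile of $\gamma^-$ at $\xi_j$, which has positive distance from $\gamma^+$. So $\eta_k\in\mathcal M(\xi_j,\gamma^+)$ for large $k$, by Lemma 4.1. By (4.2), $\eta_k=u\xi_i$ for an initial word $u$. Both $u\Delta_i$ and $\gamma^kg\Delta_i$ are tiles at $\eta_k$ containing $\gamma^+$. Hence $u=\gamma^kg$, proving the claim.

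Take $g=1$. One of the words $\gamma^k$ and $\gamma^{k+1}$ extends the other, so $\gamma$ or $\gamma^{-1}$ is a closed word at $j$. The second case is excluded by (1), since $\gamma^-\notin\Delta_j$.

Finally, suppose that $\gamma=gw_1g^{-1}$ with $w_1$ closed at $i$. The claim gives $w_1=u^{-1}\gamma u$ for an initial word $u$ of $\gamma\gamma\gamma\cdots$. By (1), $w_1$ is a rotation of the word $\gamma$. ∎

# Part 2. The return cocycle

## 5. Exponential moments and non-arithmeticity

Let $\mathcal B(r)$ be the set of $g\in\Gamma$ for which some geodesic segment from $\overline B(o,r)$ to $\overline B(go,r)$ lies in $\Gamma\overline B(o,r)$.

**Lemma 5.1.** *For every $r$, the series $\sum_{g\in\mathcal B(r)}e^{-sd(o,go)}$ converges for some $s<\delta$.*

*Proof.* We first prove convergence at $s=\delta$. By (2.1), $D_\xi(o,go)$ is bounded uniformly for $g\in\mathcal B(r)$ and $\xi\in\Xi$. Likewise $D_\xi(o,\xi_1)$ is bounded uniformly for $\xi\ne\xi_1$.

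So $\mathcal B(r)\cap P_1$ is finite. For $g\in\mathcal B(r)\smallsetminus P_1$, the triangle inequality bounds $D_1(o,g^{\pm1}\xi_1)$. It also bounds $D_\xi(\xi_1,g\xi_1)$ for all $\xi\notin\{\xi_1,g\xi_1\}$. Hence

$$
\mathcal B(r)\smallsetminus P_1\subset F\mathcal A'_{11}F ,
$$

where $F\subset P_1$ is finite and $\mathcal A'_{11}$ is defined using a large constant $K'$ in place of $K$.

Fix $p\in P_1$ with $|p|>K'$. By Proposition 4.3(1), the elements $ap$ with $a\in\mathcal A'_{11}$ freely generate a semigroup. For $s>\delta$, the triangle inequality gives

$$
\sum_{k\ge1}\Big(\sum_{a\in\mathcal A'_{11}}e^{-sd(o,apo)}\Big)^k\le\sum_{\gamma\in\Gamma}e^{-sd(o,\gamma o)}<\infty .
$$

Thus the inner sum is at most one for $s>\delta$, and therefore also for $s=\delta$. This proves convergence at $\delta$.

Let $n_L$ be the number of $g\in\mathcal B(r)$ with $|d(o,go)-L|\le2r$. We have shown that $n_L=o(e^{\delta L})$. Fix $L$ with $n_L+2<e^{\delta L}$.

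Cut the segment associated with $g\in\mathcal B(r)$ into pieces of length $L$. This writes $g$ as a product of at most $(d(o,go)+2r)/L$ elements counted by $n_L$, followed by an element of a fixed finite set. So $\mathcal B(r)$ has $O((n_L+2)^{T/L})$ elements with $d(o,go)\le T$. ∎

**Proposition 5.2.** *Parts (2) and (3) of Theorem 1.5 hold, and $h(a)\asymp e^{-d(o,ao)}$.*

*Proof.* Let $a\in\mathcal A_{ij}$. From the geodesic $[\xi_i,a\xi_j]$, delete the horoballs based at its endpoints. The remaining segment has length $-\log h(a)$ when $(i,j)\neq(0,0)$. Its endpoints are at bounded distance from $o$ and $ao$, since $a\xi_j\in\Delta_i$ and $a^{-1}\xi_i\in\Delta_j$.

There are no deep cusps between $\xi_i$ and $a\xi_j$. So by (2.1), the segment has bounded height at every cusp. By (G1), $a\in\mathcal B(r)$ for a fixed $r$. In particular, $a$ is a product of $O(1+d(o,ao))$ elements of a finite set, which bounds $\bar\phi(a)$.

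Similarly, suppose $\mathcal M(\gamma^-,\gamma^+)=\emptyset$. Then the axis of $\gamma$ lies in $\Gamma\overline B(o,r)$ for a fixed $r$. So $\gamma$ is conjugate to some $g\in\mathcal B(r)$ with $d(o,go)\le\ell(\gamma)+2r$. Lemma 5.1 and Proposition 4.3 complete the proof. ∎

Decrease $\varepsilon_0$ so that $2(\delta-\varepsilon_0)>\max_jk_j$. By (4.4) and (G2),

$$
\sum_e\sup|e'|^{\,\delta-\varepsilon_0}<\infty.\tag{5.1}
$$

**Lemma 5.3 (Non-arithmeticity).** *The closed words generate $\Gamma$. If $t\in\mathbb R$ and $\chi\in\widehat A$ satisfy $\chi(w)e^{-it\ell(w)}=1$ for all closed words $w$, then $t=0$ and $\chi=1$.*

*Proof.* Fix $a\in\mathcal A_{11}$. For $p,p'\in P_1^*$, the group generated by closed words contains $(ap)^{-1}(ap')=p^{-1}p'$. So it contains $P_1$. By (4.3), each double coset $P_1gP_1\ne P_1$ contains a closed word. This proves the first assertion.

By (4.4), $\ell(ap)=2\log|p|-\log h(a)+O(1/|p|)$. So $\chi(p)|p|^{-2it}$ converges as $p\to\infty$ in $P_1$. For fixed $p_0\in P_1$ we have $|pp_0|/|p|\to1$, and hence $\chi(p_0)=1$.

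For $p_0\ne1$, the sequence $\log|p_0^k|$ tends to infinity with increments tending to zero. Convergence of $|p_0^k|^{-2it}$ therefore forces $t=0$. Then $\chi=1$ by the first assertion. ∎

# Part 3. Spectral theory and local mixing

## 6. Spectral theory of transfer operators

### 6.1. The operators

Let $\mathcal X=\bigsqcup_{j\ge1}\mathcal X_j$. For $\Re s>\delta-\varepsilon_0$ and $\chi\in\widehat A$, define an operator on $\operatorname{Lip}(\mathcal X)$ by

$$
\mathcal L_{s,\chi}f(x)=\sum_{e\text{ ending at }j}\chi(e)\,|e'(x)|^sf(ex)\qquad(x\in\mathcal X_j).
$$

By (5.1), the series converges in operator norm. The operator is holomorphic in $s$ and continuous in $(s,\chi)$.

Let $\sigma$ be real. By §4.2, and because every $\mathcal A_{ij}$ is nonempty, $\mathcal L_{\sigma,1}$ maps a suitable cone of positive log-Lipschitz functions into a subset of finite Hilbert diameter. The Ruelle–Perron–Frobenius theorem follows (see [Li]). Namely, $\mathcal L_{\sigma,1}$ has a simple eigenvalue $\lambda(\sigma)>0$, with a positive eigenfunction and a positive eigenmeasure, and the rest of its spectrum lies in a smaller disc. Contraction gives $\lambda'(\sigma)<0$.

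The estimates of §4.2 also give

$$
\|\mathcal L_{s,\chi}^kf\|_{\rm Lip}\ll_s\lambda(\Re s)^k\big(100^{-k}\|f\|_{\rm Lip}+\|f\|_\infty\big).
$$

So $\mathcal L_{s,\chi}$ has spectral radius at most $\lambda(\Re s)$. By Hennion's theorem [He], its essential spectral radius is at most $\lambda(\Re s)/100$.

For $\gamma\ne1$, put

$$
\tilde\ell(\gamma)=\log\big(4\sinh^2(d(o,\gamma o)/2)\big)=d(o,\gamma o)+o(1).
$$

If $l\ge1$, write the normal form as $\gamma=a_0p_1\,w\,a_l$, where $w$ is a possibly empty word. Apply the distance formula of the upper half-space to $a_0^{-1}o$ and $p_1wx$, where $x=a_lo$. This gives

$$
e^{-\tilde\ell(\gamma)}=h(a_0)\,h(a_l)\,|w'(x)|\,D_{j_1}(a_0^{-1}o,\,p_1wx)^{-2}.\tag{6.1}
$$

The last factor is comparable to $|p_1|^{-2}$. So for $\sigma>\delta-\varepsilon_0$, the Poincaré series converges exactly when $\sum_k\lambda(\sigma)^k$ does. Hence $\lambda(\delta)=1$. We decrease $\varepsilon_0$ so that $\lambda(\delta-\varepsilon_0)<2$.

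Let $\mathsf h$ and $\nu$ be the eigenfunction and eigenmeasure at $\sigma=\delta$, normalized by $\nu(\mathsf h)=1$. Set

$$
\mathsf p_x(e)=|e'(x)|^\delta\,\mathsf h(ex)/\mathsf h(x),\qquad \mu=\mathsf h\nu .
$$

Then $Pf(x)=\sum_e\mathsf p_x(e)f(ex)$ is a Markov operator with stationary measure $\mu$. For Lipschitz $f$, $P^kf\to\mu(f)$ uniformly. The support of $\mu$ is preserved by the letters and contains $w^+$ for every closed word $w$.

**Lemma 6.1.** *The operator $1-\mathcal L_{s,\chi}$ is invertible whenever $\Re s\ge\delta$ and $(s,\chi)\ne(\delta,1)$.*

*Proof.* Only $s=\delta+it$ needs proof. If invertibility fails, then $1$ is an eigenvalue, by the bound on the essential spectral radius. Write an eigenfunction as $\mathsf hf$. Then

$$
f(x)=\sum_e\mathsf p_x(e)\,\chi(e)|e'(x)|^{it}f(ex).
$$

So $|f|\le P^k|f|\to\mu(|f|)$, and $|f|$ equals its maximum on $\operatorname{supp}\mu$. By strict convexity, $f(x)=\chi(e)|e'(x)|^{it}f(ex)$ there, for every letter $e$. Evaluating along the orbit of $w^+$ gives $\chi(w)e^{-it\ell(w)}=1$ for every closed word $w$. Now apply Lemma 5.3. ∎

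### 6.2. Two generating series

Call a positive measure $\mathcal N$ on $\mathbb R\times A$ *regular* if its transform $E(s,\chi)=\int e^{-s\ell}\chi(z)\,d\mathcal N(\ell,z)$ converges for $\Re s>\delta$ and has the form

$$
E(s,\chi)=E_0(s,\chi)+\mathcal J_{s,\chi}\big((1-\mathcal L_{s,\chi})^{-1}\big).
$$

Here $E_0(s,\chi)$ is a number and $\mathcal J_{s,\chi}$ is a bounded linear functional on operators. Both are required to be continuous on $\{\Re s>\delta-\varepsilon_0\}\times\widehat A$ and holomorphic in $s$.

Fix $k\ge0$. If $\gamma$ has $l>2k$ in its normal form, write $\gamma=a_0p_1\,w_1ww_2\,a_l$, with $w_1,w_2$ words of length $k$. A *weight of depth $k$* is a bounded function $W\ge0$ on $\Gamma$ that has the form $W_1(a_0,p_1,w_1)\,W_2(w_2,a_l)$ on these elements, with $W_1,W_2\geq0$ bounded.

For a closed word $w$ with first letter $e_1$, put $\tau(w)=-\log|e_1'(e_1^{-1}w^+)|$.

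**Lemma 6.2.** *For every weight $W$ of finite depth, the following measures are regular:*

$$
\mathcal N_W=\sum_{\gamma\ne1}W(\gamma)\,\mathcal D_{(\tilde\ell(\gamma),\phi(\gamma))},\qquad
\mathcal N_{\rm cl}=\sum_{w\text{ closed}}\tau(w)\,\mathcal D_{(\ell(w),\phi(w))}.
$$

*Proof.* For $\mathcal N_W$, the elements with $l\le2k$ form the term $E_0$. By (6.1), the others give $\mathcal J_{s,\chi}((1-\mathcal L_{s,\chi})^{-1})$, where

$$
\mathcal J_{s,\chi}(S)=\sum_{w_2,a_l}W_2\,\chi(w_2a_l)\,h(a_l)^s\,|w_2'(a_lo)|^s\,(SG)(w_2a_lo),
$$

$$
G(x)=\sum_{a_0,p_1,w_1}W_1\,\chi(a_0p_1w_1)\,h(a_0)^s\,|w_1'(x)|^s\,D_{j_1}(a_0^{-1}o,p_1w_1x)^{-2s}.
$$

These series converge in norm, locally uniformly, by Proposition 5.2 and (5.1).

For $\mathcal N_{\rm cl}$ we use Ruelle's telescoping argument [Ru]. For a word $u=e_1\cdots e_l$ ending at $j$, define

$$
G_u(x)=-\chi(u)\,|u'(x)|^s\log|e_1'(e_2\cdots e_lx)|\qquad(x\in\mathcal X_j),
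$$

and let $G_u=0$ on the other components. Then $\sum_eG_{ue}=\mathcal L_{s,\chi}G_u$. Also $\sum_{|u|=l}\|G_u\|_{\rm Lip}\ll2^l$, locally uniformly in $s$.

Choose $x_u\in u\mathcal X_j$, taking $x_u=u^+$ when $u$ is closed. If $u$ is not closed, then $G_u(x_u)=0$. So the transform of $\mathcal N_{\rm cl}$ is $\sum_uG_u(x_u)$.

Let $\check u$ be $u$ with its last letter removed. Telescoping $G_u(x_u)$ over the initial words of $u$ shows that the transform equals $\mathcal J_{s,\chi}((1-\mathcal L_{s,\chi})^{-1})$, where

$$
\mathcal J_{s,\chi}(S)=\sum_u\big[(SG_u)(x_u)-(SG_u)(x_{\check u})\big].
$$

The second term is omitted when $u$ is a single letter. Otherwise $x_u$ and $x_{\check u}$ are at distance $O(100^{-|u|})$, so this functional is bounded. ∎

### 6.3. The leading pole

We identify a small $\theta\in V^*$ with the character $z\mapsto e^{i\theta(\bar z)}$. Near $(\delta,0)$, let $\lambda(s,\theta)$ be the simple eigenvalue of $\mathcal L_{s,\theta}$ close to $1$ [Ka]. Put $\bar\ell=-\lambda'(\delta)>0$.

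**Proposition 6.3.** *For every sufficiently small ball $U\subset V^*$ about $0$, there is a continuous function $\Psi:U\to[0,\infty)$, vanishing only at $0$, with the following properties.*

1. *As $\theta\to0$, $\;1-\lambda(\delta,\theta)=(\bar\ell+o(1))\Psi(\theta)$.*
2. *For every regular measure there is a bounded continuous function $\varrho$ on $U$ such that*

$$
E(s,\chi)=\mathbf 1_U(\chi)\,\frac{\varrho(\chi)}{s-\delta+\Psi(\chi)}+E_1(s,\chi).
$$

*Each compact segment of the line $\Re s=\delta$ has a neighborhood on which $E_1(\cdot,\chi)$ is holomorphic and bounded, uniformly in $\chi\in\widehat A$.*

*Proof.* By Rouché's theorem, $1-\lambda(s,\theta)=(s-s(\theta))\,\mathsf k(s,\theta)$ near $(\delta,0)$. Here $s(\theta)$ and $\mathsf k$ are continuous, $\mathsf k$ is holomorphic in $s$, $s(0)=\delta$, and $\mathsf k(\delta,0)=\bar\ell$. Put $\Psi=\delta-s(\theta)$. This gives (1).

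Near $(\delta,0)$, the operator $(1-\mathcal L_{s,\theta})^{-1}$ is a bounded holomorphic term plus the spectral projection divided by $1-\lambda(s,\theta)$. Together with Lemma 6.1 and compactness, this gives (2).

It remains to see that $\Psi$ is real and positive away from $0$. Consider $\mathcal N_W$ with $W=1$. Its residue at the trivial character is positive, since $\mathsf h$, $\nu$ and $G$ are positive. So for small $\theta$, its transform has exactly one pole near $\delta$, namely $s(\theta)$. The symmetry $\gamma\mapsto\gamma^{-1}$ shows that this transform is real for real $s>\delta$. By reflection, $s(\theta)$ is real. Lemma 6.1 gives $s(\theta)<\delta$ for $\theta\ne0$. ∎

## 7. Expansion of the leading eigenvalue

Give $V$ an inner product for which the spaces $U_k$ are orthogonal, with projections $\pi_k$. Put $\alpha_j=2\delta-k_j$. Call a rank $k\ge1$ *heavy* if $2\delta-k\le2$, and call $j$ heavy if $k_j$ is.

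**Lemma 7.1.** *There are linear maps $L_j:\mathbb R^{k_j}\to V$, with image the span of $\bar\phi(P_j)$, such that the following holds with $\omega=\theta\circ L_j$. We have $|\theta(p)|\ll|\omega||p|$ on $P_j$. If $j$ is heavy, there is $c_j>0$ such that, as $\omega\to0$,*

$$
\sum_{p\in P_j^*}\frac{1-\cos\theta(p)}{|p|^{2\delta}}\sim\begin{cases}c_j|\omega|^{\alpha_j}&\alpha_j<2,\\ c_j|\omega|^2\log(1/|\omega|)&\alpha_j=2.\end{cases}
$$

*Proof.* Write $k=k_j$ and $\alpha=\alpha_j$. Fix $x_0\in E_j$, and put $y(p)=px_0-x_0\in\mathbb R^k$. By (G2), $|p|=|y(p)|+O(1)$, and the points $y(p)$ form a finite union of translates of a lattice. Let $\rho_j$ be their density.

On the subgroup acting by translations, $\bar\phi=L_j\circ y$ for a linear map $L_j$. A power of each element of $P_j$ lies in this subgroup, so $\bar\phi(P_j)\subset\operatorname{im}L_j$. Decomposing $P_j$ into cosets gives $\theta(p)=\omega(y(p))+O(|\omega|)$.

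If $\alpha<2$, the sum divided by $|\omega|^\alpha$ is a Riemann sum. Its terms are controlled by $1-\cos\theta(p)\ll\min(1,|\omega|^2|p|^2)$. It therefore tends to $\rho_j\int_{\mathbb R^k}(1-\cos y_1)|y|^{-k-\alpha}dy$.

If $\alpha=2$, the terms with $|p|>1/|\omega|$ contribute $O(|\omega|^2)$. For the others,

$$
1-\cos\theta(p)=\tfrac12\omega(y(p))^2+O(|\omega|^2|p|+|\omega|^4|p|^4).
$$

Summing gives $\tfrac12\rho_j|\omega|^2\int_{1<|y|<1/|\omega|}y_1^2|y|^{-k-2}dy+O(|\omega|^2)$, as required. ∎

For $\vartheta\in V^*$, let $\vartheta_0$ be the form that equals $\vartheta$ on the spaces $U_k$ with $k$ not heavy, and vanishes on the others.

**Proposition 7.2.** *As $T\to\infty$, locally uniformly in $\vartheta\in V^*$,*

$$
T\,\Psi(\vartheta\circ B_T^{-1})\longrightarrow\Psi_\infty(\vartheta)=Q(\vartheta_0)+\sum_{j\text{ heavy}}c_j'\,|\vartheta\circ\pi_{k_j}\circ L_j|^{\alpha_j}.
$$

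*Here $c_j'>0$, $Q$ is a positive definite quadratic form in $\vartheta_0$, and $\Psi_\infty(\vartheta)>0$ for $\vartheta\ne0$. If $U$ is small enough, there are $c,\beta>0$ such that*

$$
T\,\Psi(\vartheta\circ B_T^{-1})\ge c|\vartheta|^\beta\tag{7.1}
$$

*whenever $T$ is large, $|\vartheta|\ge1$ and $\vartheta\circ B_T^{-1}\in U$.*

*Proof.* Let $\vartheta_T\to\vartheta$ and put $\theta=\vartheta_T\circ B_T^{-1}$. Then $\sqrt T\,\theta\to\vartheta_0$. For heavy $j$, the image of $L_j$ lies in $\bigoplus_{k\ge k_j}U_k$, so

$$
b_{k_j}(T)\,\theta\circ L_j\to\vartheta\circ\pi_{k_j}\circ L_j.\tag{7.2}
$$

**Step 1: the law of a letter.** Let $\mathbb E$ be expectation for the probability vector $\mathsf p(e)=\int\mathsf p_x(e)\,d\mu(x)$. By (4.4), for $e=(a,p)$ ending at $j$ we have $\mathsf p(e)\asymp h(a)^\delta|p|^{-2\delta}$. More precisely,

$$
\mathsf p(e)=h(a)^\delta\,\mathsf h(a\xi_j)\,\nu(\mathcal X_j)\,|p|^{-2\delta}\big(1+O(1/|p|)\big).\tag{7.3}
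$$

If $j$ is heavy, put $Z(e)=\bar\phi(a)$ and $v(e)=\theta(p)$. Otherwise put $Z(e)=\bar\phi(ap)$ and $v(e)=0$. Then $\theta(e)=u+v$, where $u=\theta(Z)$.

By Proposition 5.2 and Lemma 7.1, $\mathbb E|Z|^2<\infty$. Put $X=\vartheta_0(Z)$. Since $\vartheta_0$ vanishes on the heavy cusp groups, $X(e)=\vartheta_0(e)$. Dominated convergence gives

$$
T\,\mathbb E(1-\cos u)\to\tfrac12\mathbb EX^2 .
$$

By (7.2), (7.3) and Lemma 7.1, $T\,\mathbb E(1-\cos v)$ tends to $\sum_{j\text{ heavy}}c_j''|\vartheta\circ\pi_{k_j}\circ L_j|^{\alpha_j}$, with $c_j''>0$.

For heavy $j$ and $b=b_{k_j}(T)$, the sum $\sum_p|p|^{-2\delta}\min(1,|p|/b)$ is $O(b^{-\alpha_j}\log b)$ if $\alpha_j\le1$, and $O(b^{-1})$ if $\alpha_j>1$. In both cases it is $o(T^{-1/2})$. On letters with $j$ heavy, $Z$ depends only on $a$. Hence

$$
\mathbb E\big[(1+|Z|^2)\min(1,|v|)\big]=o(T^{-1/2}).\tag{7.4}
$$

The difference between $1-\cos(u+v)$ and $(1-\cos u)+(1-\cos v)$ is $O((|u|+u^2)\min(1,|v|))$. By (7.4), its expectation is $o(1/T)$.

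**Step 2: perturbation.** Put $\mathcal Q=\mathcal L_{\delta,\theta}-\mathcal L_{\delta,0}$ and $\mathcal Q_0f=\sum_eX(e)|e'|^\delta f\circ e$. By (7.4) and dominated convergence,

$$
\|\sqrt T\mathcal Q-i\mathcal Q_0\|\ll\mathbb E\big|\sqrt T(e^{i(u+v)}-1)-iX\big|\to0 .
$$

Let $\mathcal R$ be the inverse of $1-\mathcal L_{\delta,0}$ on $\ker\nu$, extended by $\mathcal R\mathsf h=0$. The second-order formula for a simple eigenvalue [Ka] reads

$$
\lambda(\delta,\theta)-1=\mathbb E(e^{i\theta(e)}-1)+\nu(\mathcal Q\mathcal R\mathcal Q\mathsf h)+O(\|\mathcal Q\|^3).
$$

Take real parts and use Step 1 and Proposition 6.3(1). This proves the asserted convergence, with $c_j'=c_j''/\bar\ell$ and

$$
2\bar\ell\,Q(\vartheta_0)=\mathbb EX^2+2\nu(\mathcal Q_0\mathcal R\mathcal Q_0\mathsf h).
$$

**Step 3: positivity.** We now know that $1-\lambda(\delta,\theta)=O(1/T)$. On the other hand, $\sqrt T(\lambda(\delta,\theta)-1)\to i\,\mathbb EX$. So $\mathbb EX=0$.

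It follows that the Lipschitz function $F=\mathsf h^{-1}\mathcal R\mathcal Q_0\mathsf h$ satisfies $F(x)=\sum_e\mathsf p_x(e)(X(e)+F(ex))$. By stationarity,

$$
2\bar\ell\,Q(\vartheta_0)=\int\sum_e\mathsf p_x(e)\big(X(e)+F(ex)-F(x)\big)^2d\mu(x).
$$

If this vanishes, then $X(e)=F(x)-F(ex)$ on $\operatorname{supp}\mu$. Evaluating along the orbit of $w^+$ gives $\vartheta_0(w)=0$ for every closed word $w$. By Lemma 5.3, $\vartheta_0=0$.

For heavy $k$, the images of the maps $\pi_k\circ L_j$ with $k_j=k$ span $U_k$. Hence $\Psi_\infty>0$ away from $0$.

**Step 4: the lower bound.** There are $c>0$ and $T_0\ge3$ such that $S\,\Psi(\vartheta'\circ B_S^{-1})\ge c$ whenever $|\vartheta'|=1$ and $S\ge T_0$. Shrink $U$ so that $|\theta\circ B_{T_0}|<1$ on $U$.

Let $\theta=\vartheta\circ B_T^{-1}\in U$ with $|\vartheta|\ge1$ and $T\geq T_0$. Choose $S\in(T_0,T]$ with $|\theta\circ B_S|=1$. Then $\Psi(\theta)\ge c/S$. Also $|\vartheta|\le\|B_S^{-1}B_T\|\le(T/S)^{1/\beta}$, where $\beta=\min(1,\alpha_1,\dots,\alpha_m)$. This proves (7.1). ∎

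The function $e^{-\Psi_\infty}$ is integrable. It is a product of characteristic functions of symmetric stable laws. So

$$
\mathsf g(y)=(2\pi)^{-\dim V}\int_{V^*}e^{-i\vartheta(y)-\Psi_\infty(\vartheta)}\,d\vartheta
$$

is a bounded continuous probability density with $\mathsf g(0)>0$.

## 8. The local limit theorem

**Theorem 8.1.** *Let $\mathcal N$ be regular, and let $\varrho_0$ be the residue of $E(\cdot,1)$ at $\delta$. Let $f\in C_c(\mathbb R)$ or $f(u)=e^{\delta u}\mathbf 1_{u\le0}$. As $T\to\infty$,*

$$
\int e^{-\delta\ell}f(\ell-T)\,d\mathcal N\to\varrho_0\int f ,
$$

*and, uniformly in $z\in A$,*

$$
N(T)\int_{\mathbb R\times\{z\}}e^{-\delta\ell}f(\ell-T)\,d\mathcal N=\varrho_0\,\mathsf g(B_T^{-1}\bar z)\int f+o(1).
$$

*Proof.* We use band-limited test functions, as in [Br]. Fix an integer $J>\kappa+1$. Let $\mathcal F$ be the space of continuous functions $f$ with $|f(u)|\ll(1+|u|)^{-J-2}$ and compactly supported Fourier transform $\hat f(t)=\int f(u)e^{itu}du$. For such $f$, the transform $\hat f$ is of class $C^J$.

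Choose a Schwartz function $\varphi\ge0$ in $\mathcal F$ with integral one. Then $f_0=(1+|u|)^{-J-2}*\varphi$ belongs to $\mathcal F$ and is comparable to $(1+|u|)^{-J-2}$.

For $f\in\mathcal F$ and $\sigma>\delta$,

$$
\int e^{-\sigma\ell}f(\ell-T)\chi(z)\,d\mathcal N=\frac1{2\pi}\int\hat f(t)\,e^{itT}E(\sigma+it,\chi)\,dt .
$$

Insert Proposition 6.3(2). The polar term is the Laplace transform of $\varrho(\chi)e^{(\delta-\Psi(\chi))\ell}\mathbf 1_{\ell>0}$.

Let $\sigma\downarrow\delta$. On the left, this is justified by monotone convergence for $f=f_0$ and $\chi=1$, and then by dominated convergence in general. Integrate the $E_1$ term by parts $J$ times. Uniformly in $\chi$, we obtain

$$
\int e^{-\delta\ell}f(\ell-T)\chi(z)\,d\mathcal N=\mathbf 1_U(\chi)\,\varrho(\chi)\int_{-T}^\infty e^{-(T+u)\Psi(\chi)}f(u)\,du+O(T^{-J}).
$$

The case $\chi=1$ is the first assertion for $f\in\mathcal F$.

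For the second, multiply by $\overline{\chi(z)}$ and integrate over $\widehat A$. On $U$, the Haar probability measure is $(2\pi)^{-\dim V}|A_{\rm tor}|^{-1}d\theta$. The range $|u|>T/2$ contributes $O(T^{-J})$, which is $o(1/N(T))$.

In the remaining range, substitute $\theta=\vartheta\circ B_T^{-1}$. After multiplication by $N(T)$, the integral becomes

$$
(2\pi)^{-\dim V}\iint e^{-i\vartheta(B_T^{-1}\bar z)}\ \mathbf 1_U(\theta)\,\mathbf 1_{|u|\le T/2}\,\varrho(\theta)\,e^{-(T+u)\Psi(\theta)}f(u)\,du\,d\vartheta .
$$

By Proposition 7.2 and (7.1), the product of all factors after the first converges in $L^1$ to $\varrho_0e^{-\Psi_\infty(\vartheta)}f(u)$. This proves the second assertion for $f\in\mathcal F$, uniformly in $z$.

Finally, let $f$ be as in the statement, and let $\varepsilon>0$. Squeeze $f$ between compactly supported continuous functions, up to an error $\varepsilon f_0$. Convolving these with $\varphi(u/\varepsilon')/\varepsilon'$ for small $\varepsilon'$ gives $f_\pm\in\mathcal F$ with

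$$
f_--2\varepsilon f_0\le f\le f_++2\varepsilon f_0,\qquad \int|f_+-f_-|<\varepsilon .
$$

Since $\mathcal N$ is positive and $\mathsf g$ is bounded, both assertions pass to $f$. ∎

## 9. Closed geodesics, local mixing and orbital counting

### 9.1. Proof of Theorem 1.1

Let $\gamma_0$ be primitive and represented by a closed word $w_0$. By Proposition 4.3, the closed words conjugate to $\gamma_0^k$ are the rotations of $w_0^k$. There are $|w_0|$ of them, and the values of $\tau$ on them add up to $\ell(\gamma_0)$. Moreover, $\gamma_0^k$ is represented by a closed word exactly when $\gamma_0$ is.

By Proposition 5.2 and (G3), proper powers and unrepresented classes contribute exponentially less than $e^{\delta T}$. So for some $\varepsilon>0$, uniformly in $z$,

$$
\mathcal N_{\rm cl}([0,T]\times\{z\})=\sum_{\ell(\gamma_0)\le T,\ \phi(\gamma_0)=z}\ell(\gamma_0)+O(e^{(\delta-\varepsilon)T}),
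$$

where the sum is over primitive classes. The same holds without the condition on $\phi$.

Geodesics shorter than $T-\sqrt T$ are negligible. So we may replace the weight $\ell(\gamma_0)$ by $T(1+o(1))$. Now apply Theorem 8.1 with $f(u)=e^{\delta u}\mathbf 1_{u\le0}$. Its first assertion and (G3) give $\varrho_0=1$. Its second assertion gives the theorem. ∎

### 9.2. Proofs of Corollaries 1.3 and 1.4

Apply Theorem 8.1 to $\mathcal N_W$ with $W=1$, whose residue is positive. The condition $d(o,\gamma o)\le T$ is equivalent to $\tilde\ell(\gamma)\le\log(4\sinh^2(T/2))=T+o(1)$. Corollary 1.3 follows.

By partial summation, $\sum_{\gamma\in\ker\phi}e^{-\delta d(o,\gamma o)}$ diverges exactly when $\int^\infty dT/N(T)$ does. Since $q\le\dim V\le2\kappa$, this happens exactly when $\kappa\le1$.

The group $\ker\phi$ is non-elementary, because it contains the commutator subgroup. By the Hopf–Tsuji–Sullivan dichotomy [Ro, Théorème 1.7], divergence of this series gives conservativity and ergodicity, and convergence gives complete dissipativity. The explicit criterion follows from the formula for $\kappa$. ∎

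### 9.3. Proof of Theorem 1.2

For $F\in C_c(\overline{\mathbb H}\times\overline{\mathbb H}\times\mathbb R)$, put

$$
S_t(F,\gamma)=e^{-\delta d(o,\gamma o)}F\big(\gamma o,\gamma^{-1}o,d(o,\gamma o)-t\big).
$$

**Proposition 9.1.** *The limit $S(F)=\lim_{t\to\infty}\sum_{\gamma\in\Gamma}S_t(F,\gamma)$ exists. Uniformly in $z\in A$,*

$$
N(t)\sum_{\phi(\gamma)=z}S_t(F,\gamma)=\mathsf g(B_t^{-1}\bar z)\,S(F)+o(1).
$$

*Proof.* Suppose the last variable of $F$ is confined to a fixed interval. Theorem 8.1 with $W=1$ bounds both expressions by $O(\|F\|_\infty)$, uniformly in $z$ and large $t$. So we may replace $d(o,\gamma o)$ by $\tilde\ell(\gamma)$. We may also assume that $F(x,y,u)=F_1(x)F_2(y)f(u)$ with $F_1,F_2\ge0$.

Identify $\overline{\mathbb H}$ with the closed unit ball centered at $o$. The maps $a_0p_1:\mathcal X_{j_1}\to\overline{\mathbb H}$ are uniformly Lipschitz. Indeed, $p_1\mathcal X_{j_1}$ is at $D_{j_1}$-distance at least $10$ from $a_0^{-1}o$, which has height at most one.

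Thus the initial segment $(a_0,p_1,w_1)$ of depth $k$ determines $\gamma o$ up to $O(100^{-k})$. Inverting the normal form, $(w_2,a_l)$ determines $\gamma^{-1}o$ to the same accuracy.

Given $\varepsilon>0$, there is therefore a weight $W$ of finite depth with

$$
|F_1(\gamma o)F_2(\gamma^{-1}o)-W(\gamma)|\le\varepsilon\qquad(\gamma\in\Gamma).
$$

Apply Theorem 8.1 to $\mathcal N_W$ and let $\varepsilon\to0$. ∎

The passage to mixing is Roblin's change of variables [Ro]. Let $\nu_o$ be the Patterson–Sullivan measure, and put $\rho(x,y)=e^{-(x|y)_o}$, where $(x|y)_o$ is the Gromov product. In Hopf coordinates, with $\nu_o$ suitably normalized, the lift of $\mathsf m$ to $\mathrm T^1\mathbb H$ is

$$
d\widetilde{\mathsf m}=\rho(\xi^-,\xi^+)^{-2\delta}\,d\nu_o(\xi^-)\,d\nu_o(\xi^+)\,ds .
$$

Write $f_i$ as the sum of the $\ker\phi$-translates of some $\tilde f_i\in C_c(\mathrm T^1\mathbb H)$. The correlation in Theorem 1.2 is then $\sum_{\phi(\gamma)=z}I_t(\gamma)$, where

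$$
I_t(\gamma)=\int\tilde f_1(\gamma^{-1}\mathcal G_tv)\,\tilde f_2(v)\,d\widetilde{\mathsf m}(v).
$$

Put $u=d(o,\gamma o)-t$. The term $I_t(\gamma)$ vanishes unless $u$ lies in a fixed bounded interval. Substituting $\xi^+=\gamma\eta$ and using conformality gives

$$
e^{\delta d(o,\gamma o)}I_t(\gamma)=\iiint\frac{\tilde f_1\big(\gamma^{-1}\xi,\eta,s-u-2\log\rho(\gamma^{-1}o,\eta)\big)\,\tilde f_2(\xi,\gamma\eta,s)}{\rho(\gamma^{-1}o,\eta)^{2\delta}\,\rho(\xi,\gamma\eta)^{2\delta}}\,d\nu_o(\xi)\,d\nu_o(\eta)\,ds .
$$

For $x,y\in\partial\mathbb H$, define

$$
F(x,y,u)=\iiint\frac{\tilde f_1\big(y,\eta,s-u-2\log\rho(y,\eta)\big)\,\tilde f_2(\xi,x,s)}{\rho(y,\eta)^{2\delta}\,\rho(\xi,x)^{2\delta}}\,d\nu_o(\xi)\,d\nu_o(\eta)\,ds .
$$

This function is continuous with compact support. Extend it to an element of $C_c(\overline{\mathbb H}\times\overline{\mathbb H}\times\mathbb R)$.

Let $x$ and $y$ be the radial projections of $\gamma o$ and $\gamma^{-1}o$. For large $t$, both integrands vanish unless $\xi$ is bounded away from $x$ and $\eta$ is bounded away from $y$. On that set, $\gamma\eta$ is uniformly close to $x$, and $\gamma^{-1}\xi$ is uniformly close to $y$. Hence

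$$
I_t(\gamma)=S_t(F,\gamma)+o\big(e^{-\delta d(o,\gamma o)}\big)\qquad(t\to\infty),
$$

uniformly in $\gamma$, and the error vanishes outside a fixed range of $u$. By Theorem 8.1, the errors are negligible in both sums of Proposition 9.1.

The sum of $I_t(\gamma)$ over all of $\Gamma$ is a correlation on $\mathrm T^1M$. So mixing (G3) identifies $S(F)=\mathsf m_\phi(f_1)\,\mathsf m_\phi(f_2)$. The second assertion of Proposition 9.1 is now Theorem 1.2. ∎

## References

[AD] J. Aaronson, M. Denker, Local limit theorems for partial sums of stationary sequences generated by Gibbs–Markov maps, *Stoch. Dyn.* 1 (2001).

[Ba] M. Babillot, On the mixing property for hyperbolic systems, *Israel J. Math.* 129 (2002).

[BP1] M. Babillot, M. Peigné, Homologie des géodésiques fermées sur des variétés hyperboliques avec bouts cuspidaux, *Ann. Sci. École Norm. Sup.* 33 (2000).

[BP2] M. Babillot, M. Peigné, Asymptotic laws for geodesic homology on hyperbolic manifolds with cusps, *Bull. Soc. Math. France* 134 (2006).

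[BBFS] M. Bestvina, K. Bromberg, K. Fujiwara, A. Sisto, Acylindrical actions on projection complexes, *Enseign. Math.* 65 (2019).

[Bo] B. Bowditch, Geometrical finiteness for hyperbolic groups, *J. Funct. Anal.* 113 (1993).

[Br] L. Breiman, *Probability*, Addison-Wesley, 1968.

[DOP] F. Dal'bo, J.-P. Otal, M. Peigné, Séries de Poincaré des groupes géométriquement finis, *Israel J. Math.* 118 (2000).

[EFL] N. Enriquez, J. Franchi, Y. Le Jan, Stable windings on hyperbolic surfaces, *Probab. Theory Related Fields* 119 (2001).

[Ep] C. Epstein, Asymptotics for closed geodesics in a homology class, the finite volume case, *Duke Math. J.* 55 (1987).

[He] H. Hennion, Sur un théorème spectral et son application aux noyaux lipchitziens, *Proc. Amer. Math. Soc.* 118 (1993).

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1995.

[KS] A. Katsuda, T. Sunada, Homology and closed geodesics in a compact Riemann surface, *Amer. J. Math.* 110 (1988).

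[KOP] D. M. Kim, H. Oh, W. Pan, Higher-rank local mixing for cusped positive representations, arXiv:2610.12254.

[La] S. Lalley, Closed geodesics in homology classes on surfaces of variable negative curvature, *Duke Math. J.* 58 (1989).

[LP] J. Li, W. Pan, Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps, *Invent. Math.* 231 (2023).

[Li] C. Liverani, Decay of correlations, *Ann. of Math.* 142 (1995).

[OP] H. Oh, W. Pan, Local mixing and invariant measures for horospherical subgroups on abelian covers, *Int. Math. Res. Not.* (2019).

[Pa] W. Pan, Local mixing on abelian covers of hyperbolic surfaces with cusps, arXiv preprint.

[PS] R. Phillips, P. Sarnak, Geodesics in homology classes, *Duke Math. J.* 55 (1987).

[Po] M. Pollicott, Homology and closed geodesics in a compact negatively curved surface, *Amer. J. Math.* 113 (1991).

[PoS] M. Pollicott, R. Sharp, Orbit counting for some discrete groups acting on simply connected manifolds with negative curvature, *Invent. Math.* 117 (1994).

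[Re1] M. Rees, Checking ergodicity of some geodesic flows with infinite Gibbs measure, *Ergodic Theory Dynam. Systems* 1 (1981).

[Re2] M. Rees, Divergence type of some subgroups of finitely generated Fuchsian groups, *Ergodic Theory Dynam. Systems* 1 (1981).

[RL] J. Rivera-Letelier, A connecting lemma for rational maps satisfying a no-growth condition, *Ergodic Theory Dynam. Systems* 27 (2007).

[Ro] T. Roblin, Ergodicité et équidistribution en courbure négative, *Mém. Soc. Math. Fr.* 95 (2003).

[Ru] D. Ruelle, An extension of the theory of Fredholm determinants, *Publ. Math. IHÉS* 72 (1990).

[Su] D. Sullivan, Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups, *Acta Math.* 153 (1984).

[Ya] W. Yang, Statistically convex-cocompact actions of groups with contracting elements, *Int. Math. Res. Not.* (2019).
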